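\documentclass{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}\newcommand{\LL}{\mathsf L}\newcommand{\vs}{\varsigma}
\newcommand{\cS}{\mathcal S}\newcommand{\cK}{\mathcal K}\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\mathfrak d}\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}
\newcommand{\ax}{\mathrm{ax}}\newcommand{\odd}{\mathrm{odd}}

\begin{document}
\title[Vacuum formation from small data]{Finite time vacuum formation from arbitrarily small data for the quantum Euler equations on tori}
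\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small data global regularity fails for the quantum Euler equations on $\T^d$, $d\ge8$, at every Sobolev regularity. For every constant density and every $s$, there are smooth irrotational data $\delta$-close in $H^s$ to the fluid at rest whose solution forms vacuum in a time polynomial in $1/\delta$. This follows from a result for the defocusing cubic Schr\"odinger equation (NLS): solutions starting arbitrarily close to a constant in $H^s$ develop vortices and reach arbitrarily large amplitude. The proof combines an energy cascade, whose resonances are tuned by auxiliary low modes, with a parametric instability which spreads the energy over a lattice sphere and focuses it in space.
\end{abstract}
\maketitle

\section{Introduction and main results}

The quantum Euler equations, or quantum hydrodynamic (QHD) system, are
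\begin{equation}\label{QHD}
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho v)=0,\\
\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\frac12\nabla\rho^2=\dfrac{\e^2}{2}\rho\nabla\Big(\dfrac{\Delta\sqrt\rho}{\sqrt\rho}\Big),
\end{cases}\qquad x\in\T^d=(\R/2\pi\Z)^d .
\end{equation}
We consider irrotational flows with positive density. In this class the system is locally well posed at high regularity \cite{BMM}. We ask whether small smooth perturbations of a rest state $(m,0)$ are global.

On $\R^d$, $d\ge3$, the answer is positive for localized irrotational perturbations \cite{AH}, while large data can form vacuum \cite{Au}. On tori there is no dispersive decay, and the known results are lower bounds on the lifespan. For typical parameters, data of size $\delta$ in $H^s$ give solutions living for a time $\delta^{-n}$, where $n$ is arbitrarily large if $s$ is large \cite{FGL,FIM,BFM}. Giuliani and Scandone \cite{GS} constructed solutions of \eqref{QHD} whose Sobolev norms grow by an arbitrary factor. Their solutions keep an almost constant density, and they asked whether the rest states are unstable in the Sobolev topology. We show that in high dimension this instability can end in a singularity.

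\begin{theorem}\label{th:qhd}
Let $d\ge8$, $m,\e>0$ and $s\ge1$. There is $C=C(s)$ such that, for every small enough $\delta>0$, system \eqref{QHD} has a smooth irrotational solution on $[0,T_*)\times\T^d$, with $T_*\le\delta^{-C}$, such that
\[
\|\rho(0)-m\|_{H^s}+\|v(0)\|_{H^s}\le\delta,\qquad
\lim_{t\uparrow T_*}\min_x\rho(t,x)=0,\qquad
\int_0^{T_*}\|\operatorname{div}v(t)\|_{L^\infty}dt=\infty .
\]
\end{theorem}

The dimension does not depend on $s$, and no arithmetic condition is imposed on $m$ or $\e$. Thus every $C^\infty$ neighborhood of every rest state contains data which blow up. At each fixed regularity, the guaranteed lifespan is no better than polynomial.

\subsection{Connection with NLS and growth of the amplitude}
Theorem \ref{th:qhd} is obtained, through the Madelung transform, from the following result on
\begin{equation}\label{NLS}
i\partial_tu=-\Delta u+|u|^2u,\qquad x\in\T^d .
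\end{equation}

\begin{theorem}\label{th:nls}
Let $d\ge8$, $m>0$ and $s\ge1$. There are $C=C(s)$ and $c=c(m)>0$ such that, for every small enough $\delta>0$, equation \eqref{NLS} has a smooth solution on $[0,T]\times\T^d$, $T\le\delta^{-C}$, with the following properties:
\begin{enumerate}
\item $u(0)$ is a trigonometric polynomial and $\|u(0)-\sqrt m\|_{H^s}\le\delta$;
\item on the boundary of some flat two-dimensional disc, $|u(T)|\ge c\,\delta^{-1/2}$ and $u(T)$ has winding number one. In particular $u(T)$ vanishes in the disc.
\end{enumerate}
\end{theorem}

Conclusion (2) is open with respect to the datum in the Wiener algebra. Since $m$ may be small, the theorem also gives data arbitrarily small in $H^s$ whose solutions reach arbitrarily large $L^\infty$ norm.

\medskip\noindent\textbf{Overview of related results.}
Arbitrarily large growth of Sobolev norms for \eqref{NLS} on $\T^2$ is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, with time bounds by Guardia and Kaloshin \cite{GK}. Growth near plane waves and finite gap tori was obtained in \cite{Hani,GHHMP,GS}, where closeness is measured in $H^s$ with $s<1$ or in the Wiener algebra. A quasilinear equation is treated in \cite{CGIS}. Recently Chen \cite{Ch1} constructed solutions on $\T^2$ whose $H^s$ norm tends to infinity, also starting $H^s$-close to any plane wave when $s\ge2$. He has announced smooth solutions with the optimal growth exponent \cite{Ch2}.

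These theorems concern Sobolev norms, and the high modes they create have small amplitude. A solution of \eqref{NLS} stays smooth while it is bounded, and its Madelung transform stays smooth while it has no zeros. So Sobolev growth alone does not produce a singularity of \eqref{QHD}. Implosion for supercritical defocusing NLS, including the cubic equation for $d=8$, is known for large data \cite{MRRS,CGSS}. To our knowledge, no growth of the amplitude and no formation of zeros was known from data close to a constant in high Sobolev norms.

We borrow the idea of a chain of heteroclinic transfers from \cite{CKSTT}, and the reduction of the plane wave from \cite{FGL,GS}. Chen \cite{Ch1,Ch2} also uses auxiliary low modes to compensate frequency shifts, by a different mechanism based on one-dimensional integrability. The squares $O_j$ below appear in \cite{Ch2}. We use no result of these two papers.

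\subsection{Open problems and perspectives}
We do not reach the physical dimensions, and the question remains open for $2\le d\le7$. We use two coordinates for tuning and one for the last wave of the cascade. Five more are needed so that a lattice sphere of radius $N$ has many more than $N^2$ points. The data we construct are exceptional, and we do not know how large the set of singular data is.

\medskip\noindent\textbf{Notation.}
We identify a function with its Fourier coefficients. We write $\|\cdot\|_p$ for the $\ell^p$ norm, $\ell^1_s$ for $\ell^1$ with weight $(1+|n|)^s$, and $\langle\cdot\rangle$ for the spatial mean. The vector field of a Hamiltonian $W$ is $V_W=-i\partial_{\bar w}W$. The factors $w_n$ and $\bar w_n$ of a monomial have signs $+$ and $-$. The monomial \emph{conserves} a function $q(n)$ if $\sum\pm q(n)=0$. The functions $1$, $n$, $|n|^2$ are called number, momentum and energy. The \emph{divisor} of the monomial with respect to $\sum\Omega_n|w_n|^2$ is $\sum\pm\Omega_n$.

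\section{Proof of the main results}

Both theorems follow from the next one, proved in Section \ref{sec:3}.

\begin{theorem}\label{th:mu}
Let $s\ge1$ be an integer. For every small enough $\mu>0$ there is a solution $u\in C([0,T];\ell^1)$ of \eqref{NLS} on $\T^8$, with $T\le\mu^{-C(s)}$ and $\|u(0)-\sqrt\mu\|_{\ell^1_s}\le\mu^{s+99}$, such that $|u(T)|\ge c\mu^{1/4}$ and $u(T)$ has winding number one on the boundary of a flat disc. The constant $c>0$ is absolute.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:nls}]
We may assume that $s$ is an integer, and that $d=8$ by taking solutions independent of the other variables. The flow is continuous in $\ell^1$ and propagates smoothness while the $\ell^1$ norm is bounded. So we may approximate the datum of Theorem \ref{th:mu} in $\ell^1_s$ by a trigonometric polynomial. Take $L=\lceil1/\delta\rceil$ and $\mu=m/L^2$. The solution $Lu(L^2t,Lx)$ starts at $H^s$ distance $O(L^{s+1}\mu^{s+99})=o(\delta)$ from $\sqrt m$. On the rescaled circle its modulus is at least a constant times $L\mu^{1/4}=m^{1/4}L^{1/2}$.
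\end{proof}

\begin{proof}[Proof of Theorem \ref{th:qhd}]
Let $u$ be given by Theorem \ref{th:nls} with $2m/\e^2$, $s+d$, $\delta^2$ in place of $m$, $s$, $\delta$. Then $\psi(t)=\frac{\e}{\sqrt2}u(\frac\e2t)$ solves $i\e\partial_t\psi=-\frac{\e^2}2\Delta\psi+|\psi|^2\psi$. Let $T_*$ be the first time at which $\psi$ has a zero. On $[0,T_*)$ the pair $\rho=|\psi|^2$, $v=\e\operatorname{Im}(\nabla\psi/\psi)$ is a smooth irrotational solution of \eqref{QHD}, see \cite[Section 2]{GS}. Its datum is $O(\delta^2)$-close to $(m,0)$ in $H^s$. Since $\psi$ is continuous, $\min\rho\to0$ as $t\uparrow T_*$. Finally, the continuity equation gives $\min\rho(t)\ge\min\rho(0)\exp(-\int_0^t\|\operatorname{div}v\|_{L^\infty})$.
\end{proof}

\section{Vortex formation for the NLS equation}\label{sec:3}

\noindent\textbf{Idea and plan of the proof.}
A wave of small energy and frequency $N$ has amplitude $O(1/N)$. Spread coherently over $N^3$ modes, the same energy gives an amplitude larger by a factor $N^{3/2}$. We therefore move a fixed amount of energy to a frequency $N$ which is a huge power of its inverse. Then we let the resulting wave decay into pairs of modes on a sphere in $\Z^5$.

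The first difficulty is that the constant shifts the frequency of the mode $n$ by about $-\mu^2/2|n|^2$. When $s$ is large, this shift destroys all the resonances of the cascade. However, a low mode $\tau$ of mass $I$ shifts the frequency of the modes orthogonal to $\tau$ by $4I$, through three-wave interactions with the constant. We give each wave of the cascade its own low mode, which we call a \emph{tuner}. The tuners restore the resonances we want and remove the others.

The second difficulty is that the cascade has about $\log N$ steps and lasts about $N^2$, far longer than the instability time of its first steps. We follow it by a topological shooting argument.

The third difficulty is that the final wave is larger in $\ell^1$ than the small divisors allow. We handle it with a Strichartz estimate, which we carry through the normal form.

\medskip\noindent\textbf{Parameters.}
Set $\beta=\mu^{s+100}$ and $\alpha=\beta^{s+100}$. Choose an even integer $J$, and powers of two $Q$ and $P$, such that
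\[
N:=2^{J/2}\asymp\alpha^{-1000},\qquad Q\asymp\mu^{7/8}\beta^{-1},\qquad P\asymp J^3Q .
\]
Thus $\mu^2/Q^2\asymp\mu^{1/4}\beta^2$. Put $\vs=N^{-R}$ and $\epsilon_0=\vs^R$. We first take $R$ large in terms of $s$, then the order $r$ of the normal form large in terms of $R$ and $s$, and finally $\mu$ small. Constants $C$ in exponents are absolute. The symbol $\LL$ denotes any quantity bounded by a power of $\log(1/\mu)$, where the power may depend on $r$ and $s$.

\subsection{The \texorpdfstring{$\Lambda$}{Lambda} set}
We work on the lattice
\[
\Lambda=\{n=(\ell,P\xi,P\zeta):\ \ell\in\Z^2,\ \xi\in\Z^5,\ \zeta\in\tfrac N2\Z\}.
\]
We call $\ell$ the \emph{label} of $n$ and $\eta=(\xi,\zeta)$ its \emph{transverse part}. We view $\Z[i]$ as the plane of the first two coordinates of $\xi$, and define
\[
\Lambda_Q=\{\ell\in Q\Z^2\},\qquad\Lambda_0=\{\xi\in\Z[i],\ \zeta\in N\Z\},\qquad\Lambda_\odd=\{\zeta\notin N\Z\}.
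\]
All our solutions are even in $x_2$ and invariant under the quarter turn in $(x_3,x_4)$. We identify a mode with its mirror image under $n_2\mapsto-n_2$, using $\sqrt2\cos(n_2x_2)$ as basis function when $n_2\neq0$.

A \emph{species} $a$ is a set of modes with label $\ell_a=Q(\sx_a,\pm\sy_a)$. Let $X_j=J^2+12j$, $X_*=X_{J+1}$ and $O_j=\{i^k(1+i)^j:0\le k\le3\}$. The species are the following.
\[
\begin{array}{l|l|l}
\text{species}&(\sx_a,\sy_a)&(\xi,\zeta)\\\hline
B_j,\ 0\le j\le J+1&(X_j,17)&O_j\times\{0\}\text{ if }j\le J,\quad(0,N)\text{ if }j=J+1\\
E_j,\ 0\le j\le J&(X_j+15,8)&O_{j+1}\times\{0\}\text{ if }j<J,\quad(0,N)\text{ if }j=J\\
C_j,\ 0\le j\le J&(X_j-15,8)&0\text{ if }j<J,\quad(0,-N)\text{ if }j=J\\
D_j,\ 0\le j\le J&(X_j-12,1)&0\text{ if }j<J,\quad(0,-N)\text{ if }j=J\\
G&(X_*+16,17)&0\\
F_1,\ F_2&(X_*+8,25),\ (X_*+8,9)&\{|\xi|=N/2\}\times\{N/2\}
\end{array}
\]
Let $\Sigma=F_1\cup F_2$, and let $\cS$ be the union of the other species. A species is \emph{low} if $\eta=0$ and \emph{high} otherwise. A species in $\cS$ is \emph{planar} if $\xi\ne0$, and $\cS_\ax$ is the union of those with $\xi=0$.

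We identify species with the basis vectors of a free $\Z$-module. Let $\cL$ be the submodule generated by
\[
r_{2j+1}=2B_j-E_j-C_j,\qquad r_{2j+2}=E_j+C_j-B_{j+1}-D_j,\qquad r_*=B_{J+1}+G-F_1-F_2 .
\]
We call these vectors \emph{steps}, ordered as $1,\dots,k_0,*$ with $k_0=2J+2$. The species with positive coefficient in a step are its \emph{inputs}, and the others are its \emph{outputs}. In step $2j+1$, the ``two inputs'' are $B_j$ counted twice. We need four properties.

\begin{itemize}
\item[(P1)] Every element of $\cL$ conserves $1$, $\ell_1$, $|\ell|^2$, $\zeta$ and $|\eta|^2$. This follows from $17^2=15^2+8^2$, $2\cdot15^2+2\cdot8^2=2\cdot12^2+17^2+1$ and $2\cdot8^2+2\cdot17^2=25^2+9^2$.
\item[(P2)] The labels have distinct slopes and distinct lengths, and these lengths have ratios $1+O(1/J)$. A point $t\ell_a$ of $\frac Q2\Z^2$ has $2t\sy_a\in\Z$. So if its length is $|\ell_{a'}|$, then $a'=a$ and $t=\pm1$.
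\item[(P3)] A nonzero element of $\cL$ has nonzero entries at the inputs of its first step and at the outputs of its last step. Its planar part is never a single entry $\pm1$. Indeed, if the first step is $2j+1$, then the entry of $B_j$ is even and nonzero. If it is $2j+2$ with $j<J$, and the entry of $E_j$ is $\pm1$, then the entry of $B_{j+1}$ is odd.
\item[(P4)] Let $n\ne n'$ be points of $\cS\cup\Sigma$, one of them in $\cS$. Then $n\cdot n'\ne0$ and $n\cdot(n'-n)\ne0$. Indeed, the label part of each product is smaller than $P^2$, so it would have to vanish separately. But $\ell\cdot\ell'>0$, and $\ell\cdot(\ell'-\ell)=0$ forces $\ell=\ell'$ and hence $|n|=|n'|$.
\end{itemize}

We also use two facts on sums of squares. If $4^k$ divides a sum of two squares, then $2^k$ divides both numbers. If $4^k$ divides a sum of four squares, then $2^{k-1}$ divides all four numbers. In particular, when a power of two is a sum of four squares, the nonzero terms are equal.

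\subsection{Normal form}
Appendix \ref{app} defines a norm $\|\cdot\|_*$, a space $\cX\subset\ell^1$, and two quantities $|W|$ and $\dd(W)$ attached to a Hamiltonian on a domain $\{w+f:\|w\|_1<\varrho,\ \|f\|_\cX<\varrho'\}$. The first quantity is the size of the vector field. The second measures its nonlinear dependence on $f$. We always take $\varrho'\asymp\mu^{1/5}$. A term is \emph{negligible} if it can be made smaller than $\epsilon_0$ by increasing $r$. Negligible terms are moved to a forcing term.

\medskip\noindent\textbf{Step one: resonant normal form.}
We apply the usual Birkhoff normal form in $\ell^1$ to $\sum|n|^2|u_n|^2+\frac12\langle|u|^4\rangle$. The divisors are integers. The change of variables is $u+O(\|u\|_1^3)$, preserves the mass and fixes the constants. Up to terms which are negligible for $\|u\|_1\lesssim\mu^{1/5}$, we obtain $\sum|n|^2|u_n|^2+Z$. Here $Z$ is a polynomial with bounded coefficients which conserves number, momentum and energy. By Lemma \ref{le:str}, $\dd(Z)\lesssim N^{-1/8}$. We remove $\sum|n|^2|u_n|^2$ by passing to the interaction picture.

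\medskip\noindent\textbf{Step two: reduction of the constant.}
On the mass level $\mu$ we write $u=e^{i\theta}\big((\mu-\|w\|_2^2)^{1/2}+w\big)$ with $w_0=0$, as in \cite{FGL,GS}. The quadratic part of the reduced Hamiltonian is diagonal. Comparing it with the linearization of \eqref{NLS} at $\sqrt\mu$, we find that up to negligible terms it equals $\sum(\mu+\lambda_n)|w_n|^2$, where $\lambda_n=\lambda(|n|^2)$ and
\[
\lambda(p)=\sqrt{p^2+2\mu p}-p-\mu=-\frac{\mu^2}{2p}+\frac{\mu^3}{2p^2}-\frac{5\mu^4}{8p^3}+O(\mu^5p^{-4}).
\]
The cubic part is $\sqrt\mu\sum_{n\perp n'}(w_nw_{n'}\bar w_{n+n'}+\text{c.c.})$, up to coefficients $O(\mu^{3/2})$.

Apply Lemma \ref{le:av} with $\cD=\mu\|w\|_2^2$, $\gamma=\mu/2$, $\varrho=\mu^{3/2}$ and $\theta\asymp\mu$. The new Hamiltonian conserves the number, so functions of $\|w\|_2^2$ can be added to it by a change of gauge. We drop $\mu\|w\|_2^2$. One Poisson bracket shows that, up to coefficients $O(\mu)$, the quartic part can be taken to be
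\begin{equation}\label{H4}
H_4=\tfrac12\langle|w|^4\rangle_{\rm res}-\|w\|_2^4+\mathcal B,\qquad
\mathcal B=\sum_{k\ne0}\Big(\Big|\sum_{\substack{n\perp n'\\n+n'=k}}w_nw_{n'}\Big|^2-4\Big|\sum_{n\perp k}w_n\bar w_{n+k}\Big|^2\Big).
\end{equation}
The subscript ``res'' selects the monomials which conserve energy.

Apply Lemma \ref{le:av} again, with $\cD=\sum\lambda_n|w_n|^2$, $\gamma=\mu^5$, $\varrho=\mu^3$ and $\theta\asymp\mu$, and truncate at degree $r$. Quartic monomials with divisor at most $\mu^5/2$ are unchanged. By the Cauchy estimates, the coefficients of degree $k\ge6$ are $O(\mu^{12-3k})$.

\medskip\noindent\textbf{Step three: the tuners.}
For each species $a$ we choose a prime $\pi_a$ and set
\[
\tau_a=\pi_a(\sy_a,-\sx_a)\in\Z^2\times\{0\},\qquad\cC_a=\{n\in\Lambda:|n|=|\tau_a|\}.
\]

\begin{lemma}\label{le:tun}
There are distinct primes $\pi_a\equiv3\pmod4$, with $J^5\le\pi_a\le\LL$, having the following property. Consider a monomial of degree at most $r$ which conserves energy, has $|\sum\pm\lambda_n|\le\mu^5$, and has at most two factors outside $\Lambda_Q\cup\bigcup_a\cC_a$. Then it has as many positive as negative factors on each $\cC_a$.
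\end{lemma}

\begin{proof}
Let $k_a$ be the signed number of factors on $\cC_a$, and let $y_a=|\tau_a|^{-2}$. For $k\ne0$ consider the system
\begin{equation}\label{mom}
\textstyle\sum_ak_ay_a^i+\epsilon y^i+\epsilon'y'^i=0\quad(i=1,2,3),\qquad\epsilon,\epsilon'\in\{0,\pm1\},\quad y,y'\notin\{y_a\}.
\end{equation}
The set of $(y_a)_{k_a\ne0}$ for which it is solvable is semialgebraic, and it has empty interior. Otherwise $y,y'$ could be chosen smooth on an open set, and differentiating in $y_a$ would contradict the nonvanishing of a Vandermonde determinant. So this set lies in the zero set of a polynomial of degree bounded in terms of $r$. We add the polynomials $\sum k_ay_a$. There are $O(J^r)$ polynomials in all, so a random choice of the $\pi_a$ among the first $J^{r+3}$ admissible primes avoids all their zeros.

Now suppose that the monomial has $k\ne0$. The factors in $\Lambda_Q$ have $|\lambda_n|\ll\mu^5$ and $|n|^2\equiv0\pmod{Q^2}$. Since $|\sum k_ay_a|\ge1/\LL$, one of the exceptional factors has $|n|^2\le\LL$. By conservation of energy modulo $Q^2$, the other one, if present, has $|n|^2\le\LL$ or $|n|^2\ge Q^2/2$. In the latter case its $\lambda_n$ can be ignored. A nonzero sum of at most $r$ fractions of height $\LL$ has modulus at least $1/\LL$. Expanding $\lambda$ to order $\mu^4$ therefore gives a solution of \eqref{mom}, a contradiction.
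\end{proof}

Every point of $\cC_a$ has $\eta=0$ and is divisible by $\pi_a$. We move to the forcing term all monomials which do not commute with the masses $\mathcal J_a=\sum_{\cC_a}|w_n|^2$. By Lemma \ref{le:tun} each of them has at least three factors outside $\Lambda_Q$.

We now reduce the tuners as we did for the constant. We factor the phase of $w_{\tau_a}$ out of $\cC_a$, and put
\[
w_{\tau_a}=\Big(\mathcal J_a-\sum_{\cC_a\setminus\{\tau_a\}}|w_n|^2\Big)^{1/2},\qquad\mathcal J_a=\delta_a/2,\qquad\delta_a\asymp\beta^2 .
\]
The remaining modes on the circles are called \emph{circle modes}. All other modes are called \emph{ordinary}. Every monomial of the reduced Hamiltonian obeys the following laws.
\begin{itemize}
\item[(C)] Its ordinary factors conserve number, energy and $\eta$. They conserve $|n_2|$ up to a choice of signs and an error $\LL$. The first component of the momentum is conserved if a circle mode $n\in\cC_a$ is given the value $n_1-\tau_{a,1}$. This value is nonzero, divisible by $\pi_a$, and at most $3J^2\pi_a$ in modulus.
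\end{itemize}
In particular there are no linear terms, and no quadratic term couples two different circles.

\begin{lemma}\label{le:freq}
The quadratic part of the reduced Hamiltonian is $\sum\Omega_n|w_n|^2$ plus a form of norm $O(\LL\mu\beta^2)$. Here $\Omega_n=\lambda_n+\kappa(n)\cdot\delta$ for ordinary modes and $\Omega_n=\kappa(n)\cdot\delta$ for circle modes. The weight $\kappa(n)$, a vector indexed by the species, has these properties.
\begin{enumerate}
\item Let $\ell\in\frac Q2\Z^2$. If $\ell\ne0$ is parallel to $\ell_a$ or to its mirror image, then $\kappa(n)=a$. If $\ell=0$, then $\kappa(n)=2\sum_aa$. Otherwise $\kappa(n)=0$.
\item For a circle mode, the entries of $\kappa(n)$ are nonnegative and their sum is at least $1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only $H_4$ contributes at order $\beta^2$. A term $w_{\tau_a}^2\bar w_n\bar w_{n'}$ would give two points of $\cC_a$ with the same sum as two copies of $\tau_a$, possibly mirrored. Then $n$ and $n'$ would be tuners themselves. A term $|w_{\tau_a}|^2w_n\bar w_{n'}$ has $n=n'$ up to mirror image, because $n_1$, $\eta$ and $|n|$ agree. So the form is diagonal.

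The first two terms of \eqref{H4} contribute $\frac12\delta_a$ to $\Omega_n$ when $|n_2|=|\tau_{a,2}|$. They also contain $-\frac14|w_{\tau_a}|^4$, which contributes $\frac14\delta_a$ on $\cC_a$. The two mirror copies $\tau$ of a tuner have mass $\delta_a/4$ each. The positive part of $\mathcal B$ contributes only if $n\perp\tau$, and in case (1) it gives $\delta_a$ for each such copy. The negative part requires $\tau\cdot n=|\tau|^2$ or $\tau\cdot n=|n|^2$. This is impossible in case (1), since $|\tau|\le\LL\ll Q$. It is also impossible for $n\ne\tau$ on any circle, by divisibility by the primes. Finally, the tuners are almost parallel to the second axis, so no two of them are orthogonal. They therefore have no mutual interaction at this order.
\end{proof}

For $n$ in the species $a$, write $\omega_a=\Omega_n=\delta_a+\lambda_n$. We choose the $\delta_a$ by choosing the $\omega_a$. The vectors $\omega^0$ orthogonal to $\cL$ are parametrized by their entries at $B_j,E_j,F_1,F_2$, through
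\[
\omega^0_{C_j}=2\omega^0_{B_j}-\omega^0_{E_j},\qquad\omega^0_{D_j}=2\omega^0_{B_j}-\omega^0_{B_{j+1}},\qquad\omega^0_G=\omega^0_{F_1}+\omega^0_{F_2}-\omega^0_{B_{J+1}} .
\]
Consider the signed sums of at most $r$ of the weights listed in Lemma \ref{le:freq}. There are at most $\LL$ of them. Choosing the free entries at random in $[1.4\beta^2,1.6\beta^2]$, we can arrange that
\begin{equation}\label{dioph}
|k\cdot\omega^0|\ge\beta^2/\LL
\end{equation}
for every such sum $k$ which is an integer vector outside $\cL$, or whose entries add up to at least $1/4$ in modulus. We then change the entries at $C_j,D_j,G$ so that
\begin{equation}\label{par}
-r_k\cdot\omega=\sigma_k\,\mu^{3/4}\beta^2,\qquad\sigma_k\in[-1,1],\qquad k=1,\dots,k_0,*.
\end{equation}
The $\sigma_k$ will be shooting parameters.

\medskip\noindent\textbf{Step four: the last averaging.}
Apply Lemma \ref{le:av} with
\[
\cD=\sum\Omega_n|w_n|^2,\qquad\gamma=\mu^{1/2}\beta^2,\qquad\varrho=\mu\beta,\qquad\theta=\LL\mu^{1/2},
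\]
and truncate at degree $r$. Call the resulting Hamiltonian $\cK$. It depends continuously on the parameters.

\begin{proposition}\label{pr:nf}
The monomials of $\cK$ obey \textup{(C)} and have divisor at most $\gamma$. Moreover:
\begin{enumerate}
\item The quadratic part is $\cD+O(\LL\mu\beta^2)$. The coefficients of degree $k\ge5$ are at most $\varrho^{-k}$, and $\dd(\cK-\cD)\le N^{-0.11}$.
\item Quartic monomials with a factor in $\Lambda_Q$ have coefficient $O(1)$. If all four factors are in $\Lambda_Q$ and the divisor is at most $\gamma/2$, the coefficient is that of $H_4$ up to $O(\mu^{1/3})$.
\item If a monomial has exactly two factors with $\xi\ne0$, its coefficient depends on $\xi$ only through $|\xi|$.
\item Start with $\mathcal J_a=\delta_a/2$. As long as $t\le N^3$ and $w$ is the sum of a sequence of $\ell^1$ norm at most $\alpha^{1/2}$ and one of $\cX$ norm at most $\mu^{0.24}$, equation \eqref{NLS} reads $\dot w=V_\cK(w)+\mathcal E$, where
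\[
\|\mathcal E\|_*\le N^C(\epsilon_0+z^2),\qquad\|1_{\Lambda'}\mathcal E\|_*\le N^C(\epsilon_0+z)\|1_{\Lambda'}w\|_* .
\]
Here $z(t)=\sup_{t'\le t}\|1_{\Lambda\setminus\Lambda_Q}w(t')\|_*$, and $\Lambda'$ is the complement of any sublattice containing $\Lambda_0$.
\item If $\|w\|_{\ell^1_s}\le\beta^2$, then $\|u-\sqrt\mu\|_{\ell^1_s}\le\LL\beta$ up to a constant phase. If $w=w'+f$ with $\|w'\|_1\le\alpha^{1/2}$ and $\|f\|_\cX\lesssim\mu^{1/4}$, then $u=e^{i\theta}e^{it\Delta}f+O(\mu^{1/2})$ in $\ell^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The laws (C) are preserved by brackets. Item (1) follows from Lemma \ref{le:av}, the Cauchy estimates and Remark \ref{re:red}.

For (2), we first show that no cubic monomial has a factor in $\Lambda_Q$. By (C), such a monomial would have a second ordinary factor with the same energy, hence in $\Lambda_Q$, and one circle mode. This contradicts conservation of $n_1$ modulo $Q$. So in Step four the quartic monomials in question receive no contribution from brackets of cubic terms. Brackets involving quadratic terms change their coefficients by $O(\theta)$. Terms of higher degree containing tuners contribute $O(\LL\mu^{-6}\beta^2)$.

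For (3), note that no monomial has exactly one factor with $\xi\ne0$. So the monomials in (3) are generated only from monomials of the same kind and from monomials with no such factor. At each stage their coefficients and divisors depend on $\xi$ only through $|\xi|$.

In (4), the term $\mathcal E$ has three sources. The first is the negligible remainders and Taylor tails. The second is the monomials discarded in Step three. Their vector field is quadratic in the modes outside $\Lambda_Q$, and by (C) the map of Step four preserves the sequences supported in $\Lambda_Q$. The third is the drift of the $\mathcal J_a$, which is caused by the first two. This gives the first bound. The second follows because all these vector fields and maps preserve the sequences supported in a sublattice containing $\Lambda_0$.

Item (5) follows from the estimates on the changes of variables in Lemma \ref{le:av}, and from their versions in $\ell^1_s$.
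\end{proof}

\subsection{Resonant interactions}

\begin{lemma}\label{le:free}
Consider a monomial of $\cK$ whose factors lie in $\cS\cup\Sigma$, with the possible exception of one \emph{free} factor or of two free factors of the same sign. Then each free factor is ordinary, has label in $\frac Q2\Z^2$, and has weight equal to a species $a$. We say that it \emph{stands for} $a$. The signed sum of the weights of all factors belongs to $\cL$.
\end{lemma}

\begin{proof}
Suppose that exactly one free factor is a circle mode. The other free factor, if any, has $Q^2\mid|\ell|^2$ and so lies in $\Lambda_Q$. This contradicts conservation of $n_1$ modulo $Q$. Suppose that both free factors are circle modes. Then the entries of the total weight add up to at least $1/2$ in modulus, and \eqref{dioph} shows that the divisor exceeds $\gamma$.

So the free factors are ordinary. The sum of their $|\ell|^2$ is divisible by $Q^2$, hence their labels lie in $\frac Q2\Z^2$. All factors then have $|\lambda_n|\lesssim\mu^{1/4}\beta^2$, and \eqref{dioph} forces the total weight to lie in $\cL$. Its entries add up to zero. By conservation of number, the entries of the free weights therefore add up to the number of free factors. By Lemma \ref{le:freq}(1), each free weight is a single species.
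\end{proof}

The next proposition describes the terms which can change the $\ell^2$ norm of the modes outside $\cS\cup\Sigma$ at the linear level. Call a species \emph{late} if $|\eta|^2\ge N^2/4$.

\begin{proposition}\label{pr:res}
\textup{(i)} The flow of $\cK$ preserves the sequences supported in $\cS$, and those supported in $\cS_\ax\cup\Sigma$. Its linearization at a point supported in $\cS$ preserves each of $\cS$, $\Sigma$ and the complement of $\cS\cup\Sigma$.

\textup{(ii)} Consider a monomial of $\cK$ with two factors $n,n'\notin\cS\cup\Sigma$ of the same sign, and all other factors in $\cS$. These other factors include either two high ones, or one high one and a low one whose steps are a bounded distance apart.

\textup{(iii)} Suppose that the monomial in \textup{(ii)} is quartic, and that $n,n'$ are both in $\Lambda_0$ or both in $\Lambda_\odd$. Then its factors in $\cS$ belong to two different high species, or one of them is late.
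\end{proposition}

\begin{proof}
(i) Take a monomial with one free factor, standing for $a$. By (C) and (P1), this factor has the same $\ell_1$ as $a$, hence the same label. It then has the same $\zeta$ and the same $|\xi|$. So it belongs to $a$ unless $a$ is planar. If the other factors are in $\cS$, then $a\ne F_1,F_2$ and $\xi\in\Z[i]$. The Gaussian integers of norm $2^j$ are those of $O_j$, so the free factor is in $\cS$. If no other factor is planar, then $a$ is not planar by (P3). If exactly one other factor is in $\Sigma$, then $a\in\{F_1,F_2\}$, because $F_1$ and $F_2$ have equal entries in every element of $\cL$. This proves (i).

(ii) Let $n,n'$ stand for $a,a'$. Let $p,p',p_a,p_{a'}\in\frac{Q^2}4\Z$ be the four corresponding energies. Then
\[
p+p'=p_a+p_{a'},\qquad\lambda(p)+\lambda(p')=\lambda(p_a)+\lambda(p_{a'})+O(\gamma).
\]
We claim that
\begin{equation}\label{conv}
\min(p,p',p_a,p_{a'})<P^2\quad\Longrightarrow\quad\{p,p'\}=\{p_a,p_{a'}\}.
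\end{equation}
Indeed, otherwise the strict convexity of $1/p$ makes the two sums of $\lambda$ differ by at least $\mu^2Q^{-2}/\LL\gg\gamma$.

Suppose that $a$ is low. By \eqref{conv} we may assume $p=p_a$, so $n$ has $\eta=0$. The label of $n'$ is $O(QJ^2)$ by conservation of $n_1$. Reducing $p'=p_{a'}$ modulo $P^2$ gives $|\ell'|=|\ell_{a'}|$. By (P2) and conservation of $n_1$, the two labels are $\ell_a$ and $\ell_{a'}$. So $n\in\cS$, a contradiction. Hence $a$ and $a'$ are both high. It also follows from \eqref{conv} that
\begin{equation}\label{nolow}
\text{if $n,n'$ have the labels of $a,a'$, then both have $\eta\ne0$.}
\end{equation}

Suppose that $a$ or $a'$ is one of $F_1,F_2$. Then $\{a,a'\}=\{F_1,F_2\}$, and the labels are $(1+t)\ell_{F_1}$ and $(1-t)\ell_{F_2}$ up to mirror images. Conservation of $|n_2|$ gives $t=O(r)$. Reducing the energy modulo $P^2$, we see that $|\ell|^2$ is conserved separately. This gives $t=0$ or $t=O(J^{-4})$, so $t=0$ by (P2). If no factor is planar, then $\xi'=-\xi$, $\zeta+\zeta'=N$ and $|\eta|^2+|\eta'|^2=N^2$. By \eqref{nolow} this forces $n,n'\in\Sigma$, which is excluded. So there are planar factors, and at least two of them by (P3).

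In the remaining case there is at least one high factor, by conservation of $|\eta|^2$ in (P1). Suppose there is exactly one, $a_1$. The values of $|\eta|^2$ are powers of two, so $a$ and $a'$ each have half the value of $a_1$. By (P3), all the steps in the total weight are at bounded distance from those of $a_1$. By conservation of number, some low species has a nonzero entry in the total weight. This proves (ii).

(iii) If $n,n'\in\Lambda_\odd$, conservation of energy shows that a factor is late. So let $n,n'\in\Lambda_0$, and suppose that the conclusion fails. There are two cases.

If both factors in $\cS$ belong to the same high species $a_1$, the total weight has no low entry. It then involves only the last two steps. Since $a_1$ is not late, the weight vanishes and $a=a'=a_1$.

If one factor is low, the total weight has a single low entry, equal to $\pm1$. Apart from the last two steps, it is then $\pm r_{2j+1}$ or $\pm(r_{2j+1}+r_{2j+2})$ with $j<J$. So $a=a'=B_j$.

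In both cases $a=a'$ is planar, with some square $O_j$. The labels are $\ell_a\pm t$ with $t$ parallel to $\ell_a$, up to mirror images. The energy is too small to allow $\zeta\neq0$, and $|\xi+\xi'|^2\in\{0,2^{j+1},2^{j+2}\}$. Conservation of energy reads
\[
|2t|^2+P^2|\xi-\xi'|^2=P^2\big(2^{j+2}-|\xi+\xi'|^2\big).
\]
The right side is zero or a power of two, and the left side is a sum of four squares. Since $\sx_a>\sy_a>0$, we get $t=0$. Solving in $\Z[i]$, either $\xi,\xi'\in O_j$ or one of them vanishes. The first option gives $n\in\cS$, and the second contradicts \eqref{nolow}.
\end{proof}

\subsection{Effective finite dimensional model}
The part of $w$ in $\cS$ is $w_\cS=\sum_ab_a\Phi_a$, where
\[
\Phi_a=\sqrt2\cos(Q\sy_ax_2)\,e^{iQ\sx_ax_1}\,\Psi_a .
\]
Here $\Psi_a$ is a single exponential if $a\subset\cS_\ax$. If $a$ is planar with square $O_j$, then $\Psi_a=\Psi_j:=\frac12\sum_{\xi\in O_j}e^{iP\xi\cdot(x_3,x_4)}$.

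By Lemma \ref{le:free}, the restriction of $\cK$ to $\cS$ is a polynomial $h(I)$ in the actions $I_a=|b_a|^2$, plus monomials with nonzero weight in $\cL$. By (P4), the term $\mathcal B$ does not contribute to its quartic part. Using $\Psi_j^2=1+\Psi_{j+1}+\frac12\Psi_{j+2}$, we obtain from \eqref{H4} the following coefficients, up to $O(\mu^{1/3})$.
\begin{itemize}
\item The coefficient of $I_a^2$ is $\frac12\langle|\Phi_a|^4\rangle-1$. This is $\frac{11}{16}$ for planar species and $-\frac14$ for the others.
\item The coefficient of $I_aI_{a'}$ is $2\langle|\Phi_a|^2|\Phi_{a'}|^2\rangle-2$. For two species in the same step $k\le k_0$, it equals $1$ for $(E_j,C_j)$, and for $(B_j,E_j)$ with $j<J$. It equals $\frac52$ for $(E_j,B_{j+1})$ with $j<J$, and $0$ otherwise.
\item Let $\Gamma_k$ be the product of the inputs and the conjugate outputs of step $k$. Its coefficient is $1$. The only other quartic monomials with nonzero weight are $b_{B_j}^2\bar b_{B_{j+1}}\bar b_{D_j}$ and their conjugates, and their coefficient is $0$.
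\end{itemize}

Put $M_{2j+1}=M_{2j+2}=2^{-j}\alpha^2$. The ideal actions halfway through step $k$ are
\[
I^k=2\alpha^2B_0+\alpha^2G-\sum_{i<k}M_ir_i-\tfrac12M_kr_k .
\]
The detuning of step $k$ is $\Delta_k=-r_k\cdot\nabla h(I^k)$. By \eqref{par} and Proposition \ref{pr:nf}(1),
\begin{equation}\label{face}
\Delta_k=\sigma_k\mu^{3/4}\beta^2+O(\LL\mu\beta^2).
\end{equation}

Let $p_k$ be the product of the moduli of the outputs of step $k$. Let $q_k=\frac12|b_{B_j}|^2$ if $k=2j+1$, and $q_k=|b_{E_j}b_{C_j}|$ if $k=2j+2$. Let $\phi_k$ be a continuous argument of $\Gamma_k$. Consider step $k$ alone, with outputs of equal modulus and inputs of equal modulus. Then $p+q=M_k$ and, to leading order,
\begin{equation}\label{toy}
\frac{\dot p}{p}=g_kq\sin\phi,\qquad\frac{\dot q}{q}=-g_kp\sin\phi,\qquad\dot\phi=\Delta_k+(q-p)(g_k\cos\phi-\chi_k).
\end{equation}
Here $\chi_k$ is the coefficient of $p^2$ in the quartic part of $h(I^k-p\,r_k)$. The list above gives
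\[
\begin{array}{c|cccc}
k&2j+1,\ j<J&2j+2,\ j<J&k_0-1&k_0\\\hline
g_k&4&2&4&2\\
\chi_k&35/16&-5/8&13/4&0\\
\nu_k:=(g_k^2-\chi_k^2)^{1/2}&3.34\ldots&1.89\ldots&2.33\ldots&2
\end{array}
\]
Define $\phi_k^*\in(0,\pi)$ by $\cos\phi_k^*=\chi_k/g_k$. When $\Delta_k=0$, the segment $\phi=\phi_k^*$ is a heteroclinic orbit of \eqref{toy} which transfers all the mass to the outputs, at rate $\nu_kM_k$. We will use that
\begin{equation}\label{ratio}
1.12<\frac{\nu_kM_k}{\nu_{k+1}M_{k+1}}<1.78 .
\end{equation}

\subsection{Approximation argument}
\noindent\textbf{The initial datum.}
We take $b_{B_0}=\sqrt2\alpha$ and $b_G=\alpha$. All other $b_a$ have modulus $\vs$. We choose the phases of the $C_j$ and $D_j$ so that $\phi_k(0)=N^4\sigma_k'$, where the $\sigma'_k\in[-1,1]$ are further parameters. On $\Sigma$ we put a seed of $\ell^1$ norm at most
\[
A_0=\exp(-\mu^{1/4}N),
\]
to be specified in Section \ref{ss:end}. All other modes vanish. Then $\|w(0)\|_{\ell^1_s}\le\beta^2$, so by Proposition \ref{pr:nf}(5) the datum is as small as Theorem \ref{th:mu} requires.

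\medskip\noindent\textbf{The times.}
Let $t_1=0$, and let $t_{k+1}$ be the first time after $t_k$ at which $q_k=\mu M_k$. Let $t_k'$ be the first time after $t_{k+1}$ at which
\[
p_{k+1}=\mu M_{k+1}\qquad\text{or}\qquad q_k=\vs^{3.7}.
\]
Step $k$ is \emph{running} on $[t_k,t_k']$. Its outputs before $t_k$ and its inputs after $t_k'$ are called \emph{dormant}. We write $M(t)=M_k$ on $[t_k,t_{k+1})$.

\medskip\noindent\textbf{The tests.}
Fix small absolute constants $c_1\ll c_0$, and put $\psi_k=\phi_k-\phi_k^*$. We submit the parameters to the following tests, in the order $(a_1),(b_1),(a_2),\dots$. Each test is applied only to the parameters which passed the previous ones.
\begin{itemize}
\item[$(a_k)$] The test fails with sign $\pm$ if $\pm\psi_k(t_k)>0$.
\item[$(b_k)$] For $k<k_0$, the test fails with sign $\pm$ if $\pm\Delta_k>c_1M_k$. It also fails with sign $\pm$ if $|\Delta_k|\le c_1M_k$ and $\psi_k$ first leaves $(-c_0,c_0)$ at $\pm c_0$, before the time $t_k'$.
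\item[$(b_k)$] For $k=k_0$ and $k=*$, the test fails with sign $\pm$ if $\pm\Delta_k>0$.
\end{itemize}
The detuning $\Delta_*$ is defined in Section \ref{ss:end}. It depends continuously on the parameters and satisfies \eqref{face}.

\begin{proposition}\label{pr:chain}
Some choice of parameters passes all the tests. For this choice, the following holds up to the time $t'_{k_0-1}$. It continues to hold afterwards as long as $p_{k_0}\le M_{k_0}/2$ and the part of $w$ outside $\Lambda_0$ has norm at most $\epsilon_0^{3/4}$.
\begin{enumerate}
\item We have $t\le N^3$, all dormant amplitudes are at most $\vs^{0.99}$, and $\|w-w_\cS\|_*\le\epsilon_0^{1/2}$.
\item Each running step obeys \eqref{toy} up to errors $O(\mu^{1/4}M_k)$, with $|\psi_k|\le c_0$.
\item Let $j$ be the part of $w$ outside $\cS\cup\Sigma$. The linearized flow along $w_\cS$ increases $\|j\|_*$ at rate at most $CM(t)$. On $\Lambda_0$ and on $\Lambda_\odd$ its total amplification is at most $\vs^{-C}$.
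\end{enumerate}
\end{proposition}

\begin{proof}
We assume (1) as a bootstrap hypothesis, up to the end of the test under consideration. By Propositions \ref{pr:nf}(4) and \ref{pr:res}(i), the $b_a$ obey the equations of $\cK|_\cS$ with an error $O(\vs^{10})$. Hence the linear combinations of actions which are orthogonal to $\cL$ are constant up to $\vs^9$. This applies in particular to $I_{E_j}-I_{C_j}$. It follows that the actions have their ideal values, up to $N^C\vs^{1.9}$, apart from the progress of the running steps. In particular all high amplitudes are $O(M(t)^{1/2})$, and $\|w_\cS\|_1\le\LL\alpha$.

By Proposition \ref{pr:nf}(1), we also have the following rule. Suppose that, apart from two distinguished factors, a monomial of degree at least six has two factors of size $O(M(t)^{1/2})$ and all others in $\cS$. Then it couples the distinguished factors with strength at most $\alpha M(t)$.

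\smallskip\noindent\emph{Dormant modes.}
By (P3), a monomial whose weight involves a past step contains two dormant inputs of one step. If its weight involves a future step, it contains two dormant outputs of one step. No monomial has exactly one dormant factor. So, up to errors $O(\vs^{1.9})$, the dormant modes do not act on the others, and each dormant pair obeys
\[
i\dot b=\varpi b+\upsilon\bar b',\qquad i\dot b'=\varpi'b'+\upsilon\bar b,\qquad\varpi,\varpi'\in\R .
\]
By (P3) and the rule above, $|\upsilon|\le Cq_k+\mu^{1/4}M(t)$ for the outputs of a future step $k$. For the inputs of a past step $k$ we have $|\upsilon|\le Cp_k+\mu^{1/4}M(t)$.

The description of the running steps below gives $\int M(t)\,dt\le\LL$. It also shows that $\int_0^{t_k}q_k$ and $\int_{t_k'}p_k$ are $O(\log\frac1\mu)$. Hence a dormant pair grows by a factor at most $\mu^{-C}$. Up to the time $t_k$, the outputs of step $k$ have moduli between $\mu^C\vs$ and $\mu^{-C}\vs$, with ratio $1+O(\vs^{1/2})$. In particular $\phi_k$ is well defined on $[0,t_k]$, and $|\dot\phi_k|\le1$ there.

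\smallskip\noindent\emph{Running steps.}
At most two steps run at the same time. If $k$ and $k+1$ both run, then $q_k$ and $p_{k+1}$ are $O(\mu M_k)$, so each step changes the equations of the other by $O(\mu M_k)$. Consider any other monomial whose weight involves only running steps. By (P3) it contains the small amplitudes of these steps in pairs, so it contributes $O(\mu^{1/4}M_k)$ to their logarithmic derivatives. The additive errors $O(\vs^{1.9})$ are harmless, because the amplitudes in a step which has passed $(a_k)$ remain larger than a constant times $\vs^{1.85}$ during the test $(b_k)$. Thus \eqref{toy} holds with errors $O(\mu^{1/4}M_k)$, and $p_k+q_k=M_k(1+O(\mu^{1/4}))$. While $|\psi_k|\le c_0$ we get
\begin{equation}\label{psi}
\dot\psi_k=\Delta_k+(p_k-q_k)\,\nu_k(1+O(c_0))\,\psi_k+O(\mu^{1/4}M_k).
\end{equation}

Assume that $\psi_k(t_k)=0$ and $|\Delta_k|\le c_1M_k$. By \eqref{psi}, $|\psi_k|\le Cc_1$ until $p_k=\frac34M_k$. After that time, any exit from $(-c_0,c_0)$ is transversal. If $\pm\Delta_k\ge c_1M_k/2$, then $\pm\psi_k$ stays above $-C\mu^{1/4}$. Once $p_k\ge M_k/2$ it increases at rate at least $c_1M_k/4$. So it reaches $c_0$ before $t_{k+1}$.

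While $|\psi_k|\le c_0$, the quantity $p_k$ first grows and $q_k$ then decays, both at the exponential rate $\nu_kM_k(1+O(c_0))$ away from the midpoint. So each test lasts at most $C\log(1/\vs)/M_k$, and $t\le N^3$. Suppose that step $k+1$ satisfies the same two assumptions. Then $p_{k+1}$ grows from $\vs^2\mu^{O(1)}$ to $\mu M_{k+1}$. By \eqref{ratio}, during this time $q_k$ decays to a value in $[\vs^{3.6},\vs^{2.2}]$. Hence $t_k'$ is the time at which $p_{k+1}=\mu M_{k+1}$. The inputs of step $k$ remain below $\mu^{-C}\vs^{1.1}$ afterwards. This improves the bound on the dormant amplitudes.

\smallskip\noindent\emph{The other modes.}
In the linearized equation for $j$, the terms $w_n\bar w_{n'}$ give a skew-adjoint operator of range at most $N^2$. By Appendix \ref{app} they increase $\|j\|_*$ at rate $O(N^{-8})$. The remaining terms are those of Proposition \ref{pr:res}(ii). They give a rate $CM(t)$, and those of degree at least six give a rate $\alpha M(t)$.

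On $\Lambda_0$ and $\Lambda_\odd$ we use Proposition \ref{pr:res}(iii). The product of the amplitudes of two different high species has time integral $O(1)$ over each step except the last few. The late species are dormant until the last few steps, and over these $\int M(t)\,dt\le C\log(1/\vs)$. So the total amplification is at most $e^{CJ}\vs^{-C}\le\vs^{-C}$. This proves (3).

The part of $j$ in $\Lambda_0$ starts from zero and has a source of size $N^C\epsilon_0$. It therefore stays below $\epsilon_0^{2/3}$. The equation for the part of $w$ outside $\Lambda_0$ has no additive source. This part grows at rate at most $CM(t)+C\alpha|b_{B_{J+1}}|$, where the second term comes from the monomials of weight $r_*$ acting on $\Sigma$. Since $\alpha M_{k_0}^{-1/2}=N$, the integral of this rate up to $t'_{k_0-1}$ is at most $\LL\mu^{1/2}N$. So this part stays below $A_0^{1/2}$ throughout the tests. This closes the bootstrap.

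\smallskip\noindent\emph{Shooting.}
The time $t_k$ is a transversal crossing time, so it depends continuously on the parameters which reach the test $(a_k)$. The time $t_k'$ is lower semicontinuous. By the discussion of \eqref{psi}, the two failure sets of each test are therefore disjoint and relatively open. We pair $(a_k)$ with $\sigma_k'$ and $(b_k)$ with $\sigma_k$. On the face $\sigma_k'=\pm1$, the test $(a_k)$ fails with sign $\pm$, because $|\phi_k(t_k)-\phi_k(0)|\le N^3$. On the face $\sigma_k=\pm1$, the test $(b_k)$ fails with sign $\pm$ by \eqref{face}. Lemma \ref{le:mir} now gives parameters which pass all the tests.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:mu}}\label{ss:end}
Let $f=(f_1(\xi),f_2(\xi))$ be the part of $w$ on $\Sigma$, and write $M=M_{k_0}=\alpha^2N^{-2}$.

\medskip\noindent\textbf{The seed.}
The sphere $S=\{\xi\in\Z^5:|\xi|=N/2\}$ has $|S|\asymp N^3$ points \cite{Gr}. Hence $\|f\|_1\le\|f\|_\cX\lesssim N^{3/2}\|f\|_2$. Remove from $S$ the points with $|\xi+k|=|\xi|$ for some nonzero sum $k$ of at most $r$ elements of $\bigcup_{j\le J}O_j$. Call the remaining set $S'$. There are at most $\LL$ such $k$. Each removes $O(N^{2.1})$ points, because an integer below $N^2$ has $O(N^{1.1})$ representations as a sum of three squares. So $|S\setminus S'|=o(|S|)$. The seed is
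\[
f_1(0)=A_0\,\varphi,\qquad f_2(0)=0,\qquad\varphi(\xi)=\frac{\xi_3+i\xi_4}{N|S|}\,1_{S'}(\xi).
\]
It has the symmetries we imposed, and $\|\varphi\|_2\asymp N^{-3/2}$.

\medskip\noindent\textbf{The linearized equation on $\Sigma$.}
Consider the monomials $|f_i(\xi)|^2$ times factors in $\cS_\ax$. By Proposition \ref{pr:nf}(3), they give real frequencies $\varpi_1(t),\varpi_2(t)$ which do not depend on $\xi$. Consider next the monomials $b_{B_{J+1}}b_G\overline{f_1(\xi)f_2(-\xi)}$ times actions of $\cS_\ax$. Freezing these actions at $I^{k_0}$ gives a coupling
\[
g(t)=g_*\,b_{B_{J+1}}(t)\,b_G(t),\qquad g_*=1+O(\mu^{1/3}),
\]
which does not depend on $\xi$ either. The value of $g_*$ follows from \eqref{H4}, (P4) and the identity $4\langle\cos^2(17y)\cos(25y)\cos(9y)\rangle=\frac12$. We define $\Delta_*$ as the part of $\varpi_1+\varpi_2-\partial_{I_{B_{J+1}}}h-\partial_{I_G}h$ depending only on the actions, evaluated at $I^{k_0}$. From now on we use the parameters of Proposition \ref{pr:chain}, so $\Delta_*=0$.

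Let $A=(A_1,A_2)$ solve
\begin{equation}\label{A}
i\dot A_1=\varpi_1A_1+g\bar A_2,\qquad i\dot A_2=\varpi_2A_2+g\bar A_1,\qquad A(0)=(A_0,0),
\end{equation}
and set $\hat f_1(\xi)=A_1\varphi(\xi)$ and $\hat f_2(-\xi)=A_2\overline{\varphi(\xi)}$.

The linearized equation on $\Sigma$ has two further kinds of terms. Those with two factors of the same sign in $\Sigma$ have norm at most $\epsilon(t):=\mu^{1/4}M(t)$. Those with factors of opposite signs are skew-adjoint and contain at least two planar factors. On $S'$ they are diagonal, by the definition of $S'$. Their quartic coefficients there are $O(\mu^{1/3})$, because $25$ and $9$ differ from all the $\sy_a$ in $\cS$. So their norm on $\hat f$ is also at most $\epsilon(t)$. Note that $\int\epsilon\le\mu^{1/5}$.

We claim that, while Proposition \ref{pr:chain} applies,
\begin{equation}\label{growth}
|A(t)|\asymp A_0\exp\int_0^t|g| .
\end{equation}
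The upper bound is clear. The propagator of $(A_1,\bar A_2)$ lies in $U(1,1)$, so its norm is comparable to that of its first column. It therefore suffices to find one solution of the linear system with this growth.

During step $k_0$, the function $|g|$ grows exponentially at a rate comparable to $M$. Let $t_g$ be the time at which $|g|=C_1M$, where $C_1$ is a large constant. Then $\int_0^{t_g}|g|\le C$. Take the solution with $|A_1|=|A_2|$ for which $\psi=\arg(i\bar gA_1A_2)$ vanishes at $t_g$. It satisfies
\[
\tfrac{d}{dt}\log|A_1|=|g|\cos\psi,\qquad\dot\psi=-2|g|\sin\psi-\vartheta,\qquad\vartheta=\varpi_1+\varpi_2+\tfrac d{dt}\arg g .
\]
Since $\Delta_*=0$, we have $\vartheta=O(M)$. Hence $|\psi|\le CM/|g|$, and $\int|g|(1-\cos\psi)\le C\int M^2/|g|\le C$. This proves \eqref{growth}.

\medskip\noindent\textbf{The linear regime.}
Let $t_f$ be the first time at which $|A|=\epsilon_0$. During step $k_0$ we have $\int_0^t|g|\asymp N(p_{k_0}/M)^{1/2}$, as soon as this quantity is larger than one. By \eqref{growth}, $t_f$ occurs when $p_{k_0}\asymp\mu^{1/2}M$. In particular $t_f>t'_{k_0-1}$, and
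\begin{equation}\label{gf}
|g(t_f)|\asymp\mu^{1/4}\alpha^2N^{-1}\ge N^{-1.003}.
\end{equation}
We check that Proposition \ref{pr:chain} applies up to this time.

Write $w^\odd=f+j^\odd$ for the part of $w$ in $\Lambda_\odd$. Its equation is the linearized one, up to an error $N^C\epsilon_0^{1/2}\|w^\odd\|_*$. By Proposition \ref{pr:chain}(3),
\[
\|j^\odd(t)\|_*\le\epsilon_0^{1/3}\sup_{t'\le t}\|f(t')\|_2 .
\]
On $\Sigma$, the energy estimate gives
\begin{equation}\label{en}
\tfrac d{dt}\|f-\hat f\|_2\le(|g|+C\epsilon)\|f-\hat f\|_2+C\epsilon\sup_{t'\le t}\big(\|\hat f(t')\|_2+\|f(t')\|_2\big).
\end{equation}
By \eqref{growth} and the Gronwall lemma,
\begin{equation}\label{close}
\|f-\hat f\|_2\le C\mu^{1/5}\|\hat f\|_2 .
\end{equation}
The part of $w$ outside $\Lambda_0\cup\Lambda_\odd$ is at most $A_0^{1/2}$ at the time $t'_{k_0-1}$. Afterwards it has a source $N^C\|w^\odd\|_*^2$ and is amplified by at most $\mu^{-C}$. So the whole part outside $\Lambda_0$ is $O(\epsilon_0)$ on $[0,t_f]$, as required.

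\medskip\noindent\textbf{The nonlinear regime.}
Let $T$ be the first time at which $|A|=\mu^{1/4}$. We argue by bootstrap on $[t_f,T]\cap[t_f,t_f+N^{1.01}]$, assuming that $\|f\|_\cX\le C\mu^{1/4}$. We now write
\[
w=w_\ax+f+j,
\]
where $w_\ax$ is the part in $\cS_\ax$. Thus $j$ now includes the planar species. They are all dormant, so $\|j(t_f)\|_*\le\vs^{0.98}$.

By Proposition \ref{pr:res}(i), $V_\cK(w_\ax+f)$ is supported in $\cS_\ax\cup\Sigma$. By Proposition \ref{pr:nf}(1) and the definition of $\dd$,
\begin{equation}\label{tame}
\begin{gathered}
\|DV_\cK(w_\ax+f)-DV_\cK(w_\ax)\|_{*\to*}\le N^{-1.11},\\
\|V_\cK(w_\ax+f)-V_\cK(w_\ax)-DV_\cK(w_\ax)f\|_2\le N^{-1.1}\|f\|_2 .
\end{gathered}
\end{equation}
The second bound follows by integrating the first. The operator $DV_\cK(w_\ax)$ increases $\|j\|_*$ at rate $O(M)$, as in the proof of Proposition \ref{pr:chain}. So $\|j\|_*$ grows at rate at most $N^{-1.1}$, with a source $N^C\vs^{1.96}$, and it stays below $2\vs^{0.98}$.

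The component in $\Lambda_\odd$ of $V_\cK(w)-V_\cK(w_\ax+f)$ equals $DV_\cK(w_\ax)j^\odd$, up to $N^C\|j\|_*\|w^\odd\|_*$. Therefore $\|j^\odd\|_*\le\vs^{1/2}\sup\|f\|_2$.

By \eqref{tame}, $w_\ax$ is subject to an additional force of size at most $N^{-2.6}$. On our time interval its moduli therefore change by at most $N^{-1.58}$. Since $|b_{B_{J+1}}|\ge N^{-1.003}$, we obtain
\[
|g(t)|=|g(t_f)|\big(1+O(N^{-1/2})\big),\qquad|\vartheta|\le N^{-3/2}.
\]
In the proof of \eqref{growth} we now have $|\psi|\le N^{-0.49}$, so \eqref{growth} remains valid. By \eqref{gf}, it follows that $T-t_f\le\LL N^{1.003}$. Estimate \eqref{en} holds with $\epsilon=N^{-1.1}$, so \eqref{close} persists up to $T$. This closes the bootstrap, and $T\le N^3\le\mu^{-C(s)}$.

\medskip\noindent\textbf{The vortex.}
At time $T$ we have $|A_1|\ge|A_2|$, because $|A_1|^2-|A_2|^2$ is conserved. So $|A_1|\ge\mu^{1/4}/2$. By \eqref{close} and Proposition \ref{pr:nf}(5),
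\[
u(T)=e^{i\theta}e^{iT\Delta}\hat f(T)+O(\mu^{1/4+1/5})\qquad\text{in }L^\infty .
\]
The operator $e^{iT\Delta}$ acts on each of $F_1,F_2$ as a constant phase. Consider the plane on which $9Qx_2=\pi/2$ and $x_1=x_3=x_4=x_7=x_8=0$. The contribution of $F_2$ vanishes there. That of $F_1$ is a unimodular constant times $\sqrt2\cos(25\pi/18)A_1Y(y)$, where $y=P(x_5,x_6)$ and
\[
Y(y)=\sum_\xi\varphi(\xi)e^{i(\xi_3y_1+\xi_4y_2)}=\frac{iN}{20}(y_1+iy_2)+O(N^2|y|^2)+o(1).
\]
Here we used that $S$ is invariant under permutations and sign changes of the coordinates. Take the circle $|y|=c/N$, with $c$ a small absolute constant. On it $|Y|$ is bounded below and $Y$ has winding number one. Hence $|u(T)|\gtrsim\mu^{1/4}$ on this circle, and $u(T)$ has winding number one there. This proves Theorem \ref{th:mu}.\qed

\appendix
\section{Estimates in the Wiener algebra and a topological lemma}\label{app}

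\noindent\textbf{The spaces.}
Define
\[
\|w\|_*=c_N\sum_{k\in\Lambda}\big\|e^{-|\cdot-k|/N^{10}}w\big\|_2,
\]
where $c_N$ is chosen so that a single mode has norm one. This norm is invariant under translations and under $n\mapsto-n$, and
\[
\|w\|_2\le\|w\|_*\le\|w\|_1\le N^C\|w\|_* .
\]
It is comparable to $\|w\|_2$ on sequences whose support has diameter at most $N^2$.

Consider a skew-adjoint operator of range $N^2$, whose off-diagonal entries have bounded row sums. Its commutator with each weight is $O(N^{-8})$ times that weight. So its flow increases $\|\cdot\|_*$ at rate $O(N^{-8})$. On even sequences one uses mirror symmetric weights in this estimate, which gives an equivalent norm.

An \emph{atom} is a sequence $f$ with $\|f\|_1\le1$ and $\|f\|_2\le N^{-3/2}$, supported where $\ell$ and $\zeta$ are fixed and $\xi$ lies in a cube of side $N$. The norm $\|f\|_\cX$ is the infimum of $\sum|c_i|$ over all decompositions $f=\sum c_if_i$ into atoms. Then
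\[
\|f\|_1\le\|f\|_\cX\le N^{3/2}\|f\|_1,\qquad\|f\|_*\lesssim N^{-3/2}\|f\|_\cX .
\]
All these norms are monotone in $|f_n|$, and convolution with an element of $\ell^1$ is bounded in each of them.

\begin{lemma}\label{le:str}
Let $V$ be a multilinear map on sequences, with coefficients bounded by one and supported where momentum and energy are conserved. Any of its arguments may be conjugated. Then, for $f,f'$ in any two positions,
\begin{align*}
\|V(f,f',w_3,\dots)\|_*&\lesssim N^{-9/8}\|f\|_\cX\|f'\|_*\textstyle\prod\|w_i\|_1,\\
\|V(f,f',w_3,\dots)\|_\cX&\lesssim N^{-1/8}\|f\|_\cX\|f'\|_\cX\textstyle\prod\|w_i\|_1 .
\end{align*}
\end{lemma}

\begin{proof}
We use the estimate of Bourgain and Demeter \cite[Theorem 2.4]{BD}, together with Galilean invariance. If $\phi$ has frequencies in a cube of side $CN$ in $\Z^5$, then
\[
\|e^{it\Delta}\phi\|_{L^{14/5}(\T\times\T^5)}\lesssim_\epsilon N^\epsilon\|\phi\|_2\qquad\text{for every }\epsilon>0 .
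\]
We may assume that all sequences are nonnegative, that the $w_i$ are single modes, and that $f$ is an atom. Suppose first that $f'$ is also supported in one cube, with fixed $\ell$ and $\zeta$. Then the output lies in a bounded number of such cubes. Its pairing with a sequence $\phi$ is at most
\[
\int_{\T\times\T^5}|e^{it\Delta}f|\,|e^{it\Delta}f'|\,|e^{it\Delta}\phi| .
\]
Apply H\"older's inequality with exponents $\frac72,\frac{14}5,\frac{14}5$. For the first factor, interpolate between $L^{14/5}$ and $L^\infty$. This gives the bound
\[
N^\epsilon\|f\|_2^{4/5}\|f\|_1^{1/5}\|f'\|_2\|\phi\|_2\le N^{\epsilon-6/5}\|f'\|_2\|\phi\|_2 .
\]
The first estimate follows by almost orthogonality of the cubes, on which the weights are essentially constant. The second follows by the Cauchy--Schwarz inequality, which costs $N^{5/2}$.
\end{proof}

\noindent\textbf{Averaging.}
We treat $w$ and $\bar w$ as independent variables. Let $V$ be holomorphic on $\{w+f:\|w\|_1<\varrho,\ \|f\|_\cX<\varrho'\}$, with $V(0)=0$. Let $|V|$ be the supremum over $\|w\|_1<\varrho$ of the operator norms of $DV(w)$ on $\ell^1$, on $\cX$ and for $\|\cdot\|_*$. Define
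\[
\dd(V)=\sup_{w,f}\Big(\frac1{\varrho'}\|V(w+f)-V(w)-DV(w)f\|_\cX+N\|DV(w+f)-DV(w)\|_{*\to*}\Big).
\]
For a Hamiltonian these symbols refer to its vector field. When momentum is conserved, $|V|$ is estimated from the coefficients by Young's inequality.

\begin{lemma}\label{le:av}
Let $\cD=\sum\Omega_n|w_n|^2$ with real $\Omega_n$, and let $|W|+\dd(W)\le\theta\gamma$, where $\theta$ is small in terms of $r$. Then there is a symplectic map $\Phi$, defined on a domain whose radii are smaller by a constant factor, such that $(\cD+W)\circ\Phi=\cD+Z+\mathcal R$ and the following holds.
\begin{enumerate}
\item All monomials of $Z$ have divisor at most $\gamma$. The Hamiltonian $Z$ is obtained from $W$ by a bounded number of brackets and of multiplications of monomials by functions of their divisors.
\item Let $W^\flat$ be obtained by multiplying each monomial of $W$ by $\varpi(\text{divisor}/\gamma)$. Here $\varpi$ is a fixed even smooth function, supported in $(-1,1)$ and equal to one on $[-\frac12,\frac12]$. Then
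\[
|Z-W^\flat|\lesssim\theta^2\gamma,\qquad|\Phi-\mathrm{id}|\lesssim\theta,\qquad|\mathcal R|+\dd(\mathcal R)\lesssim\theta^r\gamma,\qquad\dd(Z)+\gamma\,\dd(\Phi)\lesssim\dd(W).
\]
\end{enumerate}
The bounds not involving $\dd$ also hold with all three norms replaced by that of $\ell^1_s$.
\end{lemma}

\begin{proof}
Lift a vector field $V$ to the variables $(w,f,f',e,e')$ by
\begin{gather*}
\dot w=V(w),\qquad\dot f=DV(w)f,\qquad\dot f'=V(w+f+f')-V(w)-DV(w)f,\\
\dot e=DV(w)e,\qquad\dot e'=DV(w+f+f')(e+e')-DV(w)e .
\end{gather*}
In linear coordinates, this system consists of copies of the flow of $V$ and of its tangent flow. So the lift preserves brackets. Put $\varkappa=\theta\gamma/\dd(W)\ge1$, and use the norm
\[
\max\big(\|w\|_1/\varrho,\ \|f\|_\cX/\varrho',\ \varkappa\|f'\|_\cX/\varrho',\ \|e\|_*,\ \varkappa N\|e'\|_*\big).
\]
Up to constant changes of the radii, the supremum of the lifted field on a ball is comparable to $|V|+\varkappa\,\dd(V)$.

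The flow of $\cD$ acts by isometries on this space. The function $W^\flat$ is the integral of $W$, composed with this flow, against a kernel of $L^1$ norm $O(1)$. The solution $\chi$ of $\{\cD,\chi\}+W=W^\flat$ is a similar integral. Its kernel has Fourier transform $(1-\varpi(\omega/\gamma))/i\omega$ up to sign, hence $L^1$ norm $O(1/\gamma)$. So the lift of $\chi$ has size $O(\theta)$. By the Cauchy estimates, the time one flow of $\chi$ conjugates $\cD+W$ to $\cD+W^\flat+W_1$, where the lift of $W_1$ has size $O(\theta^2\gamma)$. We repeat this step $r$ times on the newest remainder. Each time we truncate the Lie series at order $r$ and put the tail into $\mathcal R$. The same argument without the lift applies in $\ell^1_s$.
\end{proof}

\begin{remark}\label{re:red}
The two symplectic reductions substitute analytic functions of scalar quantities into the vector field, and multiply $w$ by such functions. The scalars are single Fourier coefficients and sums of $w_n\bar w_n$. Adding $f\in\cX$ changes these sums by $O(N^{-3/2})$, and changes their differentials by $O(N^{-3/2})$ for the norm $\|\cdot\|_*$. Single coefficients are bounded by $N^{-3/2}\|\cdot\|_\cX$, while $\|\cdot\|_\cX\le N^{3/2}\|\cdot\|_1$. By the chain rule, each reduction therefore replaces $\dd$ by at most $\beta^{-10}(\dd+N^{-1/2})$. Since $\beta^{-20}\le N^{0.001}$, the bound $\dd\le N^{-0.11}$ holds throughout Section \ref{sec:3}. In particular $\dd(W)\ll\theta\gamma$ in each application of Lemma \ref{le:av}.
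\end{remark}

\noindent\textbf{Shooting.}
We use the following form of the Poincar\'e--Miranda theorem.

\begin{lemma}\label{le:mir}
Let $\Pi_0=[-1,1]^n$. For $i=1,\dots,n$, let $U_i^+$ and $U_i^-$ be disjoint relatively open subsets of $\Pi_{i-1}$, such that $U_i^\pm$ does not meet the face $\{\sigma_i=\mp1\}$. Put $\Pi_i=\Pi_{i-1}\setminus(U_i^+\cup U_i^-)$. Then $\Pi_n\ne\emptyset$.
\end{lemma}

\begin{proof}
The sets $Y_i^\pm=(\Pi_{i-1}\setminus U_i^\pm)\cup\{\sigma_i=\mp1\}$ are closed. Put $\phi_i=\operatorname{dist}(\cdot,Y_i^+)-\operatorname{dist}(\cdot,Y_i^-)$. Then $\pm\phi_i\ge0$ on the face $\{\sigma_i=\pm1\}$, and $\pm\phi_i>0$ on $U_i^\pm$. By the Poincar\'e--Miranda theorem the $\phi_i$ have a common zero. By induction on $i$, this zero lies in every $\Pi_i$.
\end{proof}

\end{document}
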